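\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Compact paradoxical subsets of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a nonempty compact subset of the Euclidean plane that can be cut into finitely many Borel pieces and reassembled, by rotations and translations, into two copies of itself. It can be given any Hausdorff dimension in $[0,2]$. The proof rests on an online balancing theorem: a player who controls each term of a sequence only up to an adversarial error of size one can keep all sums along arithmetic progressions bounded in terms of their common difference.
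\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a nonempty subset of $\R^d$. It is called \emph{paradoxical} if there are a partition $K=A_0\sqcup\dots\sqcup A_n$ and isometries $g_j,h_j$ of $\R^d$ such that
\begin{align}
\label{eq:paradox}
K=\bigsqcup_{j=0}^n g_jA_j\ \sqcup\ \bigsqcup_{j=0}^n h_jA_j .
\end{align}
Von Neumann~\cite[\S4]{vN} asked which sets $K$ are given unit mass by some invariant, finitely additive measure. By Tarski's theorem, these are exactly the sets that are not paradoxical; see~\cite{TW}.

When $d=1$ no set is paradoxical, because the isometry group is supramenable~\cite{Rosenblatt}. When $d\geq3$ the unit ball is paradoxical, although not with Borel pieces. The plane lies in between. Banach~\cite{Banach} extended area to an invariant, finitely additive measure on all subsets of $\R^2$, so no compact set of positive area is paradoxical. On the other hand, Mazurkiewicz and Sierpi\'nski~\cite{MS} found an unbounded paradoxical subset of the plane in 1914, and Just~\cite{Just} found a bounded one in 1988. Further examples are due to Sherman~\cite{Sherman} and Burke~\cite{Burke}. None of these sets is compact, and as far as we know it has been open whether a compact planar set can be paradoxical, even with arbitrary pieces. Our main result is that it can, and with very simple pieces.

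\begin{maintheorem}
\label{thm:plane}
For every $s\in[0,2]$ there is a nonempty compact set $K\subset\R^2$ of Hausdorff dimension $s$ that satisfies \eqref{eq:paradox}, where the isometries preserve orientation, $A_0$ is closed, and $A_1,\dots,A_n$ are relatively open in $K$.
\end{maintheorem}

Our construction resembles an argument of Alhalimi, Hutchcroft, Pan, Tamuz and Zheng~\cite{AHPTZ}, who answer von Neumann's question for stationary rather than invariant measures. In the hard case they use the Green function $G$ of a random walk with step distribution $\mu$. It satisfies $G=\delta_e+\mu*G$, and so solves their equation up to an error located at the source. They cannot make this error small, and dispose of it instead by choosing where to put the source.

Our equation is ``$K=2K$''. The role of the Green function is played by the set $U$ of all descendants of a source $Y$ under two piecewise isometries. Writing $+$ for disjoint union, and identifying equidecomposable sets, it satisfies $U=Y+2U$. The set $U$ is not compact, and to make it compact we must add a limit set $L$, which is a second error. We choose the source so that the two errors cancel: if $Y$ is congruent to $L$, then
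\[
K=L+U=L+Y+2U=2(L+U)=2K .
\]

The difficulty is that the descendants of $Y$ must be disjoint, and so $Y$ and $L$ must be very thin. Thus we need a binary tree of motions, taken from a fixed finite list and branching at every step, along which a point remains in a thin closed set. We obtain it from our second result, which concerns a game. In round $t$ a player announces a number $c_t$, an adversary adds an error $\xi_t$ from the closed unit disc $\D\subset\C$, and the sum $x_t$ is recorded.

\begin{maintheorem}
\label{thm:game}
There are constants $C_1,C_2,\dots$ and functions $c_t\colon\D^t\to\C$, $t\geq0$, with the following property. For all $\xi_0,\xi_1,\ldots\in\D$, the sequence $x_t=\xi_t+c_t(\xi_0,\dots,\xi_{t-1})$ satisfies
\[
\Big|\sum_{0\leq j\leq t/q}x_{t-jq}\Big|\leq C_q\qquad\text{for all } t\geq0 \text{ and } q\geq1 .
\]
\end{maintheorem}

It is easy to handle a single $q$, by cancelling each error $q$ rounds later. But composing $n$ such rules can multiply the amplitude by $2^n$, and no time-invariant linear rule handles all $q$ at once (Remark~\ref{rem:linear}). Our proof uses the quadratic potential from Blackwell's approachability theorem~\cite{Blackwell}. Sequences of signs with bounds of this form, in the absence of an adversary, go back to Cantor, Erd\H{o}s, Schreiber and Straus; see~\cite{Erdos}.

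To pass from Theorem~\ref{thm:game} to the plane we use the maps $z\mapsto\lambda z+d$, where $d\in\Z[i]$ and $\lambda$ is a transcendental number of modulus one. Such maps already appear in~\cite{MS,Just}. We take $\lambda$ extremely close to infinitely many roots of unity. Thin closed sets in which a point can keep moving by one of finitely many isometries were constructed on the circle by Katznelson~\cite{Katznelson}; no branching is required there.

\subsection{Measures on compact subsets of Euclidean space}

Say that a compact metric space has the \emph{Banach--Ulam property} if it carries a finitely additive Borel probability measure that gives isometric Borel sets equal mass. Problem~2(a) of the Scottish Book~\cite{Scottish} asks whether this always holds. It does for countable spaces, by Davies and Ostaszewski~\cite{DO}. Mycielski~\cite{Mycielski} showed that every compact metric space has a Borel probability measure that gives isometric \emph{open} sets equal mass. Theorem~\ref{thm:plane} determines the Euclidean spaces in which all compact sets have the property.

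\begin{corollary}
\label{cor:dichotomy}
For $d\geq1$ the following are equivalent.
\begin{enumerate}[(i)]
\item For every nonempty compact $K\subset\R^d$ there is an isometry-invariant, finitely additive Borel measure $M$ on $\R^d$ with $M(K)=1$.
\item Every nonempty compact $K\subset\R^d$ has the Banach--Ulam property.
\item $d=1$.
\end{enumerate}
\end{corollary}
\begin{proof}
The isometry group of $\R$ is virtually abelian, so by~\cite{Rosenblatt} every nonempty subset of $\R$ is given unit mass by an invariant, finitely additive measure. Thus (iii) implies (i). An isometry between subsets of $\R^d$ extends to $\R^d$, so (i) implies (ii). If $d\geq2$, place the set $K$ of Theorem~\ref{thm:plane} in a plane in $\R^d$. By \eqref{eq:paradox}, a measure as in (ii) would satisfy $1=M(K)=2M(K)$.
\end{proof}

A recent preprint of Tomkowicz~\cite{Tomkowicz} announces that every compact metric space has the Banach--Ulam property. Theorem~\ref{thm:plane} contradicts this statement. We have not tried to locate the step at which that argument fails.

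The situation for stationary measures is different. Let $\Gamma$ be a finitely generated group, and let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a semigroup. It is shown in~\cite{AHPTZ} that each nonempty $A\subseteq\Gamma$ has unit mass for some finitely additive measure $M$ on $\Gamma$ with $\sum_g\mu(g)gM=M$. Let $\Gamma$ be generated by the isometries in Theorem~\ref{thm:plane}, fix $x\in K$, and take $A=\{g\,:\,gx\in K\}$. Pushing $M$ forward by $g\mapsto gx$, we see that $K$ has unit mass for a stationary measure on the plane, although it has unit mass for no invariant one.

\subsection{Necessity of a piece that is not open}

By Banach's theorem the set $K$ must have zero area, and Theorem~\ref{thm:plane} shows that there is no further restriction on its dimension. The pieces are also close to being as simple as possible.

\begin{proposition}
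If $K$ is nonempty and compact, then \eqref{eq:paradox} cannot hold with all the $A_j$ relatively open.
\end{proposition}
\begin{proof}
If the $A_j$ are all open in $K$ then they are all compact. The sets on the right of \eqref{eq:paradox} are then at distance more than some $\varepsilon>0$ from each other. Let $P(A)$ be the largest size of an $\varepsilon$-separated subset of $A$. Then $P(K)\geq2\sum_jP(A_j)\geq2P(K)$, which is impossible since $0<P(K)<\infty$.
\end{proof}

\subsection{Open questions}

Our sets are disconnected, and we do not know whether a planar continuum with Borel pieces can be paradoxical. We also do not know whether the isometries in Theorem~\ref{thm:plane} can be chosen with algebraic coefficients.

Isometries of the plane act on a horosphere of hyperbolic $3$-space, so that space also contains a compact set that is paradoxical with Borel pieces. We leave open the cases of the hyperbolic plane and of the two-sphere. The sphere seems to need a new idea, since the solvable subgroups of its isometry group are virtually abelian.

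\section{Definitions}

We identify $\R^2$ with $\C$, and write $\dim$ for Hausdorff dimension. Sets of dimension zero are totally disconnected, and are preserved by countable unions and by locally Lipschitz maps. We will also use the fact that every open cover of a compact, totally disconnected metric space is refined by a finite partition into clopen sets.

A \emph{sequence} is a family $x=(x_t)_{t\geq0}$ of complex numbers, with the convention that $x_t=0$ for $t<0$. We denote by $V$ the \emph{real} vector space of finitely supported sequences. It has the inner product $\langle x,y\rangle=\re\sum_tx_t\bar y_t$, with norm $\|\cdot\|_2$. The shift is given by $(Sx)_t=x_{t-1}$, and the Green operator of $S^q$ is
\[
G_q=\sum_{j\geq0}S^{jq}.
\]
Thus Theorem~\ref{thm:game} asserts that $|(G_qx)_t|\leq C_q$. The operator $G_q$ commutes with $S$, and
\begin{align}
\label{eq:green}
(I-S^q)G_q&=I,\\
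\label{eq:divide}
G_q&=(I+S^q+\dots+S^{T-q})\,G_T\qquad\text{if $q$ divides $T$.}
\end{align}

A map $\sigma\colon\D^T\to V$ is \emph{causal} if, for each $0\leq t<T$, the difference $\sigma(\xi)_t-\xi_t$ depends only on $\xi_0,\dots,\xi_{t-1}$. Nothing is required of the coordinates $t\geq T$. A \emph{body} is a nonempty, compact, convex set $B=-B$ in a finite dimensional subspace of $V$. A body $B$ is \emph{$T$-flexible} if for every linear $\varphi\colon V\to\R$ there is a causal map $\sigma\colon\D^T\to B$ such that $\varphi(\sigma(\xi))\leq0$ for all $\xi$.

We denote by $\Omega$ the set of finite words in $\{0,1\}$. The empty word is $\varnothing$, the length of $\omega$ is $|\omega|$, and $\omega a$ is $\omega$ followed by the letter $a$.

Given $\lambda\in\C$ with $|\lambda|=1$, a \emph{path} is a finite or infinite list $p_0,p_1,\ldots\in\C$ with $p_{t+1}-\lambda p_t\in\Z[i]$ for all $t$. Sums and differences of paths are paths, and $(\lambda^ty)_t$ is a path for every $y\in\C$.

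\section{Proofs}

We begin with the game, on which the construction in the plane depends.

\subsection{Proof of Theorem~\ref{thm:game}}

Given a body $B$, positive integers $T,m$ and $\delta>0$, let $B(T,m,\delta)$ be the set of all sums $\sum_{j=0}^{2m-1}S^{jT}b_j$ in which
\[
\sum_{j=0}^{2m-1}b_j=0,\qquad b_j\in(1+\delta)B\ \text{ for } j<m,\qquad b_j\in\delta B\ \text{ for } j\geq m .
\]
This is again a body. The first condition will give the bound on $G_T$. The next lemma says that imposing it costs an arbitrarily small increase in amplitude.

\begin{lemma}
\label{lem:step}
Let $B$ be $T$-flexible and let $\delta>0$. Then $B(T,m,\delta)$ is $mT$-flexible for all large enough $m$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the norm on the span of $B$ whose unit ball is $B$, and choose $\kappa\geq 1$ such that $\kappa^{-1}\|b\|\leq\|b\|_2\leq\kappa\|b\|$ on this span. Put $\rho=4/\delta$, and let $m$ be so large that
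\begin{align}
\label{eq:m}
\kappa\sqrt{m(\kappa^2+\rho^2)}\leq\delta m/4 .
\end{align}

Let $\varphi\colon V\to\R$ be linear. For $0\leq j<m$ define
\[
\psi_j(b)=\varphi(S^{jT}b)-\frac1m\sum_{k=m}^{2m-1}\varphi(S^{kT}b),\qquad\theta_j=\max_{b\in B}|\psi_j(b)| .
\]
After multiplying $\varphi$ by a positive constant, we may assume that $\sum_j\theta_j$ is either $m$ or $0$. Call $j$ \emph{heavy} if $\theta_j>\rho$, and \emph{light} otherwise. At most $\delta m/4$ indices are heavy.

Write $\xi\in\D^{mT}$ as $(\xi^0,\dots,\xi^{m-1})$, with $\xi^j\in\D^T$. We define $a_0,\dots,a_{m-1}\in B$ recursively. Once $a_0,\dots,a_{j-1}$ are known, put
\[
v_j=\sum_{k<j,\ k\text{ light}}a_k,\qquad r_j=\sum_{k<j,\ k\text{ light}}\psi_k(a_k).
\]
Let $\varphi_j=\psi_j$ if $j$ is heavy, and $\varphi_j=\langle v_j,\cdot\rangle+r_j\psi_j$ if $j$ is light. By flexibility there is a causal map $\sigma_j\colon\D^T\to B$, chosen as a function of $\varphi_j$ only, with $\varphi_j\circ\sigma_j\leq0$. Set $a_j=\sigma_j(\xi^j)$.

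If $j$ is light then
\begin{align*}
\|v_{j+1}\|_2^2+r_{j+1}^2
&=\|v_j\|_2^2+r_j^2+2\varphi_j(a_j)+\|a_j\|_2^2+\psi_j(a_j)^2\\
&\leq\|v_j\|_2^2+r_j^2+\kappa^2+\rho^2 ,
\end{align*}
while if $j$ is heavy then $v_{j+1}=v_j$ and $r_{j+1}=r_j$. By \eqref{eq:m}, both $\|v_m\|$ and $|r_m|$ are at most $\delta m/4$. Each heavy $j$ has $\|a_j\|\leq1$ and $\psi_j(a_j)\leq0$. Therefore
\[
\Big\|\sum_{j<m}a_j\Big\|\leq\frac{\delta m}2\qquad\text{and}\qquad\sum_{j<m}\psi_j(a_j)\leq\frac{\delta m}4 .
\]

Choose $e_j\in B$, independent of $\xi$, with $\psi_j(e_j)=-\theta_j$. For $j<m$ put $b_j=a_j+\frac\delta2e_j\in(1+\delta)B$. Then
\[
\Big\|\sum_{j<m}b_j\Big\|\leq\delta m\qquad\text{and}\qquad\sum_{j<m}\psi_j(b_j)\leq0 .
\]
Indeed, if $\sum_j\theta_j=m$ then the last sum is at most $\delta m/4-\delta m/2$, and if $\sum_j\theta_j=0$ then all its terms vanish. For $m\leq k<2m$ put $b_k=-\frac1m\sum_{j<m}b_j\in\delta B$, and define
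\[
\sigma(\xi)=\sum_{j=0}^{2m-1}S^{jT}b_j\in B(T,m,\delta).
\]
By the definition of $\psi_j$ we have $\varphi(\sigma(\xi))=\sum_{j<m}\psi_j(b_j)\leq0$.

It remains to check that $\sigma$ is causal. Let $t=jT+l$, with $0\leq j<m$ and $0\leq l<T$. Only $b_0,\dots,b_j$ contribute to $\sigma(\xi)_t$. The terms $b_0,\dots,b_{j-1}$ and the map $\sigma_j$ are determined by $\xi^0,\dots,\xi^{j-1}$. Since $\sigma_j$ is causal, it follows that $(b_j)_l-\xi_t$, and hence also $\sigma(\xi)_t-\xi_t$, depends only on $\xi_0,\dots,\xi_{t-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $T_0=1$, and let $B_0$ be the set of sequences supported at $0$ with $|x_0|\leq2$. This body is $1$-flexible: given $\varphi$, let $u$ maximize $\varphi(u,0,0,\dots)$ over $u\in\D$, and take $\sigma(\xi_0)=(\xi_0-u,0,0,\dots)$.

Put $\delta_n=2^{-n}$. By Lemma~\ref{lem:step} we can successively choose integers $m_n$, divisible by $n+2$, such that
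\[
B_{n+1}=B_n(T_n,m_n,\delta_n)\quad\text{is $T_{n+1}$-flexible, where}\quad T_{n+1}=m_nT_n .
\]
Note that $q$ divides $T_q$ for every $q\geq1$. Let $\cB_n$ be the set of finite sums $\sum_{k\geq0}S^{kT_n}b_k$ with all $b_k\in B_n$. It is convex, and contains $0$ and $B_n$.

Expand an element of $\cB_{n+1}$ using the definition of $B_{n+1}$, and collect the terms that carry a given shift $S^{kT_n}$. There are at most two of them, one from $(1+\delta_n)B_n$ and one from $\delta_nB_n$. By convexity, $\cB_{n+1}\subseteq(1+2\delta_n)\cB_n$. Hence, with $\Pi=\prod_n(1+2\delta_n)<\infty$,
\begin{align}
\label{eq:nested}
B_N\subseteq\Pi\,\cB_n\qquad\text{for all } n\leq N .
\end{align}
Taking $n=0$, we see that all entries of elements of $B_N$ have modulus at most $2\Pi$.

Fix $q$ and write $T=T_q$. Let $b=\sum_{j<2m_q}S^{jT}b_j$ be an element of $B_{q+1}$, written as in the definition. Since $\sum_jb_j=0$ we have $b=\sum_j(S^{jT}-I)b_j$, and so
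\[
G_Tb=-\sum_{j<2m_q}\ \sum_{k<j}S^{kT}b_j .
\]
Thus the sequences $G_Tb$, for $b\in B_{q+1}$, are uniformly bounded and are supported in a common finite interval. If $x\in\cB_{q+1}$ then $G_Tx$ is a sum of distinct shifts of such sequences, and boundedly many of them contribute to each entry. Hence these $G_Tx$ are uniformly bounded, and by \eqref{eq:divide} so are the $G_qx$. By \eqref{eq:nested} there is therefore a constant $C_q$ such that
\begin{align}
\label{eq:finite}
|(G_qx)_t|\leq C_q\qquad\text{for all } N>q,\ x\in B_N\text{ and } t\geq0 .
\end{align}

Finally, choose a causal map $\sigma_N\colon\D^{T_N}\to B_N$ for each $N$. Define $c_t^N(\xi_0,\dots,\xi_{t-1})=\sigma_N(\xi)_t-\xi_t$ for $t<T_N$, and $c^N_t=0$ otherwise. These functions are bounded by $2\Pi+1$. By Tychonoff's theorem, the families $(c^N_t)_{t\geq0}$ have a cluster point $(c_t)_{t\geq0}$ as $N\to\infty$, in the topology of pointwise convergence. For fixed $\xi$, $t$ and $q$, the inequality in the theorem is a closed condition on finitely many values of these functions. It holds for all large $N$ by \eqref{eq:finite}, and so it holds for the cluster point.
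\end{proof}

\begin{remark}
\label{rem:linear}
The strategy cannot be a linear filter $x=h*\xi$ with $h_0=1$. For such a filter, the bound on $G_qx$ for all $\xi$ forces $G_qh\in\ell^1$. By \eqref{eq:green} we then have $h\in\ell^1$, and $\sum_th_tz^t$ vanishes at the $q$th roots of unity. If this holds for all $q$ then, by continuity, the series vanishes on the unit circle, and so $h=0$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:plane}}

We first build a tree inside a thin set. What matters here is that the constants $C_q$ are known before the rotation is chosen.

\begin{lemma}
\label{lem:tree}
There are a transcendental number $\lambda$ with $|\lambda|=1$ and points $z_\omega\in\C$, for $\omega\in\Omega$, such that:
\begin{enumerate}[(i)]
\item $z_\varnothing=0$, and $z_{\omega a}-\lambda z_\omega\in\Z[i]$ for all $\omega\in\Omega$ and $a\in\{0,1\}$.
\item If $|\omega|=|\omega'|$ and $\omega\neq\omega'$ then $z_\omega\neq z_{\omega'}$.
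\item The closure $\Lambda$ of $\{z_\omega\,:\,\omega\in\Omega\}$ is compact, and the Cartesian power $\Lambda^k$ has dimension zero for every $k\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_q$ and $c_t$ be as in Theorem~\ref{thm:game}. We may assume that the $C_q$ are positive integers. Put $N_q=(4C_q+1)^{2q}$, and consider the condition
\begin{align}
\label{eq:liouville}
C_q|\lambda^q-1|<N_q^{-q}.
\end{align}
For each $n$, the set of $\lambda$ on the unit circle that satisfy \eqref{eq:liouville} for some $q\geq n$ is open and contains all roots of unity. By Baire's theorem, some transcendental $\lambda$ on the circle satisfies \eqref{eq:liouville} for infinitely many $q$. Fix such a $\lambda$.

Every closed disc of radius one contains two points of $\Z[i]$. Indeed, by the symmetries of the lattice we may take its center to be $a+ib$ with $0\leq b\leq a\leq1/2$, and then it contains $0$ and $1$.

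We define the points $z_\omega$, together with errors $\xi_\omega\in\D$ for $\omega\neq\varnothing$, by recursion. Put $z_\varnothing=0$. Given $\omega$ of length $t$, let $c$ be the value of $c_t$ at the errors attached to the $t$ nonempty prefixes of $\omega$, taken in order. Let $z_{\omega0}$ and $z_{\omega1}$ be two distinct points of $\lambda z_\omega+\Z[i]$ in the disc $c+\D$, and put $\xi_{\omega a}=z_{\omega a}-c$. Then (i) holds.

Let $\omega\neq\omega'$ have the same length. The difference of the two paths leading to $z_\omega$ and $z_{\omega'}$ is a path that starts at $0$ and is not identically zero. Its endpoint $z_\omega-z_{\omega'}$ is therefore the value at $\lambda$ of a nonzero polynomial over $\Z[i]$. Since $\lambda$ is transcendental, (ii) follows.

To prove (iii), fix an infinite word, and let $x_t$ be the point attached to its prefix of length $t+1$. Then $x$ is a sequence as in Theorem~\ref{thm:game}, and $x_t-\lambda x_{t-1}\in\Z[i]$ for all $t\in\Z$. Fix $q$, and put $f=G_qx$ and $D_t=f_t-\lambda f_{t-1}$. Then $|f_t|\leq C_q$, $D_t\in\Z[i]$ and $|D_t|\leq2C_q$. Applying \eqref{eq:green}, and then iterating $f_t=\lambda f_{t-1}+D_t$, we get
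\[
x_t=f_t-f_{t-q}=(\lambda^q-1)f_{t-q}+\sum_{j=0}^{q-1}\lambda^jD_{t-j}.
\]
The last sum belongs to a set of at most $N_q$ points, which contains $0$ and depends neither on $t$ nor on the word. Hence $\Lambda$ is covered by $N_q$ closed discs of radius $C_q|\lambda^q-1|$. In particular, it is compact. By \eqref{eq:liouville}, for infinitely many $q$ the set $\Lambda^k$ is covered by $N_q^k$ sets of diameter at most $2\sqrt k\,N_q^{-q}$. Since $N_q^{k-q\varepsilon}\to0$ for every $\varepsilon>0$, we conclude that $\dim\Lambda^k=0$.
\end{proof}

Fix $\lambda$, $(z_\omega)_\omega$ and $\Lambda$ as in Lemma~\ref{lem:tree}, and put
\[
\Delta=\Lambda-\Lambda,\qquad L=\Delta+\Lambda .
\]
Both sets are compact and contain $0$. Every linear image of $L$ or of $L\times L$ has dimension zero, being a linear image of a power of $\Lambda$.

Let $R=\Z[i][\lambda,\lambda^{-1}]$, and let $\Gamma$ be the countable group of all maps $z\mapsto\lambda^kz+r$, with $k\in\Z$ and $r\in R$. Along any path $(p_t)_t$ we have $p_t\in\lambda^tp_0+R$. We call a set $Z\subset\C$ \emph{wandering} if $\gamma Z\cap Z=\emptyset$ for all $\gamma\in\Gamma\setminus\{e\}$. The next lemma places the source.

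\begin{lemma}
\label{lem:source}
There are $u,\tau\in\C$ with $|u|=1$ such that $Y=uL+\tau$ is wandering and is disjoint from $\Gamma L$.
\end{lemma}
\begin{proof}
If $Y$ meets $Y+r$ for some $r\in R\setminus\{0\}$, then $u=r/(x-x')$ for some distinct $x,x'\in L$. These numbers form a set of dimension zero, so we can fix $u$ on the unit circle outside this set.

Suppose that $Y$ meets $\lambda^kY+r$, where $k\neq0$ and $r\in R$. Then
\[
\tau=\frac{ux'-\lambda^kux-r}{\lambda^k-1}
\]
for some $x,x'\in L$. Likewise, if $Y$ meets $\lambda^kL+r$, where now $k$ is any integer, then $\tau=\lambda^kx'+r-ux$ for some $x,x'\in L$. As $k$ and $r$ vary, these numbers form a set of dimension zero. We choose $\tau$ outside it.
\end{proof}

Fix such a set $Y$. The following lemma is needed only in order to prescribe the dimension of $K$. Its proof is a standard construction of a large set that avoids countably many patterns; compare Keleti~\cite{Keleti}.

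\begin{lemma}
\label{lem:dimension}
For every $s\in[0,2]$ there is a nonempty, compact, totally disconnected, wandering set $E$ that is disjoint from $\Gamma(L\cup Y)$ and has dimension $s$.
\end{lemma}
\begin{proof}
Let $\gamma_1,\gamma_2,\dots$ list each element of $\Gamma\setminus\{e\}$ infinitely often, and put $\ell_k=1000^{-k^2}$. A \emph{$k$-square} is a closed square of the grid $\ell_k\Z^2$. Say that a square $Q$ \emph{blocks} a square $Q'$ at stage $k$ if $Q'$ meets $Q\cup\gamma_kQ\cup\gamma_k^{-1}Q$. This relation is symmetric. A congruent copy of a grid square meets at most $9$ squares of that grid, so each square blocks at most $27$ squares of its own grid.

Starting from $\cQ_0=\{[0,1]^2\}$, we choose families $\cQ_k$ of $k$-squares as follows. Each $P\in\cQ_{k-1}$ contains $n_k=(\ell_{k-1}/\ell_k)^2$ $k$-squares. We select $n_k/1000$ of them in each $P$, one at a time, so that no selected square blocks another at stage $k$. This is possible. Indeed, a $k$-square in $P$ can only be blocked by a $k$-square lying in one of the at most $27$ members of $\cQ_{k-1}$ that block $P$ at stage $k$. So at any time at most $27^2n_k/1000<n_k$ of the $k$-squares in $P$ are blocked by selected squares.

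Let $F=\bigcap_k\bigcup_{Q\in\cQ_k}Q$. The squares in each $\cQ_k$ are disjoint, so $F$ is compact and totally disconnected. If $x$ and $\gamma x$ both lie in $F$ then $\gamma x=x$. Otherwise, for some large $k$ with $\gamma_k=\gamma$, they would lie in distinct members of $\cQ_k$ that block each other.

Let $\nu$ be the probability measure on $F$ that gives each member of $\cQ_k$ the mass $1000^k\ell_k^2$. A disc of radius $r\in[\ell_k,\ell_{k-1})$ meets at most $16r^2/\ell_k^2$ $k$-squares, and so has mass at most $16\cdot1000^kr^2$. Since $r<1000^{-(k-1)^2}$, this is $O(r^{2-\varepsilon})$ for every $\varepsilon>0$. By the mass distribution principle, every Borel set of positive $\nu$-measure has dimension $2$.

The union of $\Gamma(L\cup Y)$ and the set of fixed points of nontrivial elements of $\Gamma$ is $\sigma$-compact and has dimension zero, so it is $\nu$-null. Let $E'\subseteq F$ be a compact set of positive measure that is disjoint from this union. Then $E'$ is wandering, and we can take $E=E'$ if $s=2$. If $s=0$ we take $E$ to be a point of $E'$. If $0<s<2$ we use Besicovitch's theorem~\cite[Chapter~4]{Falconer}: a compact set of infinite $s$-dimensional Hausdorff measure has a compact subset of positive and finite $s$-dimensional measure. We take $E$ to be such a subset of $E'$.
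\end{proof}

We now show that every source can be steered towards $\Delta$. This is what allows us to choose the limit set before the source.

\begin{lemma}
\label{lem:steer}
Let $Z\subset\C$ be nonempty, compact and totally disconnected. There are continuous maps $w_t\colon Z\to\C$, $t\geq0$, such that $(w_t(y))_t$ is a path starting at $y$ for each $y\in Z$, and
\[
\lim_{t\to\infty}\ \sup_{y\in Z}\ \dist(w_t(y),\Delta)=0 .
\]
\end{lemma}
\begin{proof}
We first claim that for every $y\in\C$ and $\eta>0$ there is a finite path that starts at $y$, stays within distance $|y|$ of $\Delta$, and ends at a point of modulus less than $\eta$.

The $2^n$ points $z_\omega$ with $|\omega|=n$ are distinct and lie in the bounded set $\Lambda$. For large $n$, two of them are therefore at distance less than $\eta$. Subtracting the paths that lead to them, we get a path $0=p_0,p_1,\dots,p_n=p$ in $\Delta$ with $0<|p|<\eta$.

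If $|y|<\eta$ then the path of length zero proves the claim, as $0\in\Delta$. Suppose that $|y|\geq\eta$. The powers of $\lambda$ are dense in the circle, so there is a $k\geq0$ with $\re(\lambda^{k+n}y\,\bar p)\leq-\frac34|y||p|$. The path
\[
y,\ \lambda y,\ \dots,\ \lambda^ky,\ \lambda^{k+1}y+p_1,\ \dots,\ \lambda^{k+n}y+p_n
\]
stays within distance $|y|$ of $\Delta$, and its endpoint $y'$ satisfies
\[
|y'|^2\leq|y|^2-\tfrac32|y||p|+|p|^2\leq|y|^2-\tfrac12|p|^2 .
\]
Repeating this finitely many times, with the same $p$, proves the claim.

Choose $\eta_0>\max_{y\in Z}|y|$, and put $\eta_k=2^{-k}\eta_0$, $t_0=0$ and $w_0(y)=y$. Suppose that the maps $w_t$ have been defined for $t\leq t_k$, and that $|w_{t_k}|<\eta_k$ on $Z$. For $y\in Z$, let $(p^y_l)_l$ be a path given by the claim, with starting point $w_{t_k}(y)$ and with $\eta=\eta_{k+1}$. For all $y'$ in some neighborhood of $y$ in $Z$, the path
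\begin{align}
\label{eq:nearby}
l\mapsto p^y_l+\lambda^l\big(w_{t_k}(y')-w_{t_k}(y)\big)
\end{align}
starts at $w_{t_k}(y')$, stays within distance $\eta_k$ of $\Delta$, and ends at a point of modulus less than $\eta_{k+1}$.

Partition $Z$ into finitely many clopen sets, each contained in one such neighborhood, and use \eqref{eq:nearby} on each of them. Extend these paths to a common length $t_{k+1}-t_k\geq1$ by repeatedly multiplying by $\lambda$, which does not change the modulus. This defines continuous maps $w_t$ for $t_k<t\leq t_{k+1}$. They take values within distance $\eta_k$ of $\Delta$, and $|w_{t_{k+1}}|<\eta_{k+1}$ on $Z$. The lemma follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $E$ be given by Lemma~\ref{lem:dimension}, and put $Z=Y\sqcup E$. This set is compact, totally disconnected, wandering, and disjoint from $\Gamma L$. Let $(w_t)_t$ be given by Lemma~\ref{lem:steer}. For $\omega\in\Omega$ and $y\in Z$ define
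\[
\Phi_\omega(y)=w_{|\omega|}(y)+z_\omega,\qquad Z_\omega=\Phi_\omega(Z),\qquad U=\bigcup_{\omega\in\Omega}Z_\omega .
\]
Note that $\Phi_\varnothing$ is the identity, so that $Z_\varnothing=Z$.

We claim that $(\omega,y)\mapsto\Phi_\omega(y)$ is injective. We have $\Phi_\omega(y)=\gamma y$ for some $\gamma\in\Gamma$ with linear part $\lambda^{|\omega|}$, and likewise $\Phi_{\omega'}(y')=\gamma'y'$. If these points are equal then $\gamma=\gamma'$ and $y=y'$, because $Z$ is wandering. Since $\lambda$ is not a root of unity, $|\omega|=|\omega'|$. Hence $z_\omega=z_{\omega'}$, and $\omega=\omega'$ by Lemma~\ref{lem:tree}(ii).

Thus the sets $Z_\omega$ are compact and pairwise disjoint, and each $\Phi_\omega$ is a homeomorphism onto $Z_\omega$. Moreover, $U\subseteq\Gamma Z$ is disjoint from $L$. Put
\[
K=L\sqcup U .
\]
Since $E\subseteq K\subseteq L\cup\Gamma Y\cup\Gamma E$, we have $\dim K=s$.

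Because $L=\Delta+\Lambda$, we have $\dist(\Phi_\omega(y),L)\leq\dist(w_{|\omega|}(y),\Delta)$, which tends to zero uniformly in $y$ as $|\omega|\to\infty$. There are finitely many words of each length. So a sequence in $K$ either has infinitely many terms in one of the compact sets $L$ or $Z_\omega$, or else its distance to $L$ tends to zero. In both cases it has a subsequence that converges in $K$. Hence $K$ is compact. The same argument shows that each $K\setminus Z_\omega$ is compact, so each $Z_\omega$ is open in $K$.

For $a\in\{0,1\}$ define $\alpha_a\colon U\to U$ by $\alpha_a(\Phi_\omega(y))=\Phi_{\omega a}(y)$. These maps are continuous and injective, and
\begin{align}
\label{eq:setgreen}
U=Z\sqcup\alpha_0(U)\sqcup\alpha_1(U).
\end{align}
If $x=\Phi_\omega(y)$ and $t=|\omega|$ then
\[
d_a(x):=\alpha_a(x)-\lambda x=\big(w_{t+1}(y)-\lambda w_t(y)\big)+\big(z_{\omega a}-\lambda z_\omega\big)\in\Z[i].
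\]
The function $d_a$ is continuous, and it is bounded since $K$ is bounded. It is therefore locally constant on $U$ and takes finitely many values.

Next we remove $E$ from the source term in \eqref{eq:setgreen}. Let $H=\bigcup_{k\geq0}\alpha_0^k(E)$. This set meets each $Z_\omega$ in a clopen subset, so it is clopen in $U$. It satisfies $H=E\sqcup\alpha_0(H)$. Define $\beta\colon U\to U$ to be the identity on $H$ and to equal $\alpha_0$ on $U\setminus H$. Then $\beta$ is injective, and $\beta(U)=E\sqcup\alpha_0(U)$. By \eqref{eq:setgreen},
\begin{align}
\label{eq:final}
K=\big(L\sqcup\beta(U)\big)\sqcup\big(Y\sqcup\alpha_1(U)\big).
\end{align}

Let $A_1,\dots,A_n$ be the nonempty level sets of the map $(1_H,d_0,d_1)$ on $U$. They are open in $K$. On each $A_j$, the maps $\beta$ and $\alpha_1$ agree with elements $g_j$ and $h_j$ of $\Gamma$, respectively. Finally, let $A_0=L$, let $g_0$ be the identity, and let $h_0(z)=uz+\tau$, so that $h_0A_0=Y$. Then $K=A_0\sqcup\dots\sqcup A_n$, and \eqref{eq:final} is exactly \eqref{eq:paradox}.
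\end{proof}

\begin{remark}
Equation \eqref{eq:setgreen} is the analogue of the identity $G=\delta_e+\mu*G$ used in~\cite{AHPTZ}. As there, the source term is never small: it is needed in \eqref{eq:final} to supply the second copy of $L$. Note also that $h_0$ carries the closed piece $L$ onto a set that is open in $K$. This is why Theorem~\ref{thm:plane} is consistent with Mycielski's theorem on isometric open sets.
\end{remark}

\end{document}
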